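\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\cl}{c_{\mathrm{lin}}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\Proof}[1]{\noindent\textit{Proof#1. }}
\newcommand{\carre}{\hfill$\Box$\par\addvspace{4mm}}

\begin{document}

\title{Pulled and pushed fronts in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We study which part of a population drives a one-dimensional reaction-diffusion front in a heterogeneous medium. The front is split into neutral components. It is called pulled if localized components are left behind, and pushed if they keep a positive share of it. We first prove that one of these two behaviors always occurs, for every invading front in an arbitrary medium. We then decide between them for monostable reactions in stationary ergodic media, with no mixing assumption. If the minimal speed exceeds the linear speed, the critical front is pushed and attracts all steep initial data exponentially fast, with no logarithmic delay. Under a convexity or concavity condition at zero density, super-critical fronts are pulled, and all fronts are pulled in the interior of the linearly determined regime. On the boundary of this regime the classical picture can fail: we construct a random medium whose critical front is pushed although it moves exactly at the linear speed.
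\end{abstract}

\section{Introduction}

This paper is concerned with the composition of the fronts of the heterogeneous reaction-diffusion equation
\begin{equation}\label{RD}
\partial_tu=\partial_x^2u+f(t,x,u),\qquad x\in\R,
\end{equation}
where $0\le u\le1$. One may think of $u$ as the density of a species invading a habitat of uneven quality. Throughout the paper,
\begin{equation}\label{hypf}
f\hbox{ is of class }C^3\hbox{ with bounded derivatives},\qquad f(t,x,0)=f(t,x,1)=0 .
\end{equation}
We work at two levels of generality.
\begin{description}
\item[(A) Arbitrary media.] Only \eqref{hypf} is required. The reaction may be of monostable, bistable or ignition type, and its type may vary in space and time.

\item[(R) Random monostable media.] The reaction $f(x,u,\omega)$ does not depend on $t$. The variable $\omega$ ranges over a probability space $(\Omega,\mathcal F,\mathbb P)$ carrying an ergodic measure-preserving flow $(\pi_y)_{y\in\R}$. The bounds in \eqref{hypf} are uniform in $\omega$ and, for some constant $m>0$,
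$$f(x+y,u,\omega)=f(x,u,\pi_y\omega),\qquad f(x,u,\omega)\ge m\,u(1-u).$$
Periodic and almost periodic media are special cases. We set $a(x,\omega)=\partial_uf(x,0,\omega)$ and usually omit $\omega$. The basic example is
\begin{equation}\label{fB}
f_B(x,u)=a(x)\,u(1-u)(1+Bu),\qquad B\ge0,
\end{equation}
where $B$ measures the strength of a weak Allee effect.
\end{description}

For a homogeneous monostable reaction, fronts exist for all speeds $c\ge c^*$, and $c^*$ is at least the linear speed $2\sqrt{f'(0)}$ \cite{AW,HR}. Stokes \cite{St} called the critical front pushed when this inequality is strict, and pulled otherwise. A pushed front attracts all steep initial data, up to a constant shift \cite{Ro,St}. Garnier, Giletti, Hamel and Roques \cite{GGHR} showed that the same classification can be read inside the front: a localized subpopulation is lost by a pulled front, whereas it becomes a fixed positive fraction of a pushed one. This explains why an Allee effect preserves genetic diversity during an invasion \cite{RGHK}. They proposed to take the inside behavior as the definition of pulled and pushed waves for the general transition waves of \cite{BH}. This proposal raises three questions. Is every front either pulled or pushed? Does the comparison between the true speed and the linear speed still decide? Are pushed fronts still global attractors?

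The theory of fronts in non-periodic media has mostly dealt with two extreme cases. For KPP reactions, that is when $f\le a(x)u$, the speed in a random medium is given by a linear formula \cite{BN,Fr,GF}. Fronts of bounded width may then fail to exist \cite{NRRZ}, and the width of solutions can be unbounded in time \cite{CDS}. For ignition reactions, fronts exist and are stable \cite{MNRR,MRS,NR}. Zlato\v s \cite{Zl} extended the ignition theory to monostable reactions under a uniform condition, which essentially requires $2\sqrt{\sup a}$ to be smaller than the front speed of a homogeneous minorant of $f$. For general monostable reactions, Nadin \cite{Na} constructed a critical front in every medium. Pushed fronts under the sharp condition on the speeds were studied by Guo \cite{Guo} in periodic media. To our knowledge, the three questions above have remained open in random media. The difficulty is that a front which is pushed on average may cross arbitrarily long regions where it is locally pulled, so that no estimate is uniform.

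We use the model of \cite{GGHR,HN}. Given a solution $u$ of \eqref{RD} and a piecewise continuous function $v_0$ with $0\le v_0\le u(0,\cdot)$, the \emph{component} issued from $v_0$ is the bounded solution of
\begin{equation}\label{comp}
\partial_tv=\partial_x^2v+g(t,x,u(t,x))\,v,\quad t>0,\qquad v(0,\cdot)=v_0,
\end{equation}
where $g(t,x,u)=f(t,x,u)/u$. It describes a marked subpopulation that moves and reproduces like the rest, and $0\le v\le u$. The proofs in \cite{GGHR} rely on a self-adjoint operator in the moving frame, which has no analogue here. We follow instead the random boundary between two components, and ask whether it outruns the front.

Section~\ref{sec2} contains the statements. The alternative between pulled and pushed fronts is proved in Section~\ref{sec3}, and Section~\ref{sec4} collects estimates on random fronts. Sections~\ref{sec5} and~\ref{sec6} treat the pulled and pushed cases, and Section~\ref{sec7} the threshold between them.

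\section{Main results}\label{sec2}

An entire solution is a solution defined for all $t\in\R$. We say that an entire solution $0<u<1$ is \emph{invading} if there is $c_0>0$ such that, for every $\delta\in(0,1/2)$, there is $L_\delta>0$ with
\begin{equation}\label{inv}
u(t,x)\ge\delta\ \Longrightarrow\ u(t+s,x+y)\ge1-\delta\quad\hbox{for all }s\ge L_\delta,\ |y|\le c_0s .
\end{equation}
If $f\ge mu(1-u)$, every such entire solution is invading, with $c_0=\sqrt m$ and with $L_\delta$ depending only on $\delta$, $m$ and the bounds in \eqref{hypf}. This follows from interior gradient estimates and the spreading theorem of \cite{AW}. For any type of reaction, a transition front connecting $1$ to $0$ is invading as soon as its position $\xi$ satisfies $\xi(t+s)-\xi(t)\ge2c_0s-C$ for all $t\in\R$ and $s\ge0$.

\subsection{The inside structure of fronts in arbitrary media}

\begin{theo}[The alternative]\label{th1}
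In case $(A)$, let $u$ be an invading entire solution. Exactly one of the following properties holds.
\begin{itemize}
\item[i)] \emph{$u$ is pulled:} if $v_0(x)/u(0,x)\to0$ as $x\to+\infty$, then
$$\sup_{x\ge\eps t}v(t,x)\to0\ \hbox{ as }t\to+\infty,\ \hbox{ for every }\eps>0 .$$
\item[ii)] \emph{$u$ is pushed:} there is a probability measure $\Pi_0$ on $\R$, with a positive continuous density, such that every component satisfies
$$\sup_{x\ge\eps t}|v(t,x)-p(v_0)\,u(t,x)|\to0\ \hbox{ as }t\to+\infty,\ \hbox{ for every }\eps>0,$$
where $p(v_0)=\int_\R v_0(x)\,u(0,x)^{-1}\,\Pi_0(dx)$.
\end{itemize}
\end{theo}

For transition fronts, i) and ii) imply Definitions~1 and~2 of \cite{GGHR} respectively. Hence these definitions leave no intermediate case, and the share of each component always converges. For a homogeneous pushed front $U(x-ct)$, the density of $\Pi_0$ is proportional to $U^2(x)e^{cx}$ \cite{GGHR}.

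\subsection{Pulled and pushed fronts in random media}

We now turn to case $(R)$. In the spirit of \cite{Sh}, a \emph{front} is a random entire solution $U$, with $0<U<1$, $\partial_tU>0$ and $U(0,0)=1/2$, such that
\begin{equation}\label{stat}
U(T(y)+t,y+x,\omega)=U(t,x,\pi_y\omega)\qquad\hbox{and}\qquad\E\,T(1)>0 .
\end{equation}
Here $T(y)$ is the time at which $U(\cdot,y)=1/2$. The \emph{speed} of the front is $c=1/\E\,T(1)$. Its width is not required to be bounded. We shall see that a front is either almost surely pulled or almost surely pushed.

For $y\in\R$, let $u^y$ be the solution of \eqref{RD} in $\{t>0,\ x>y\}$ with $u^y(t,y)=1$ and $u^y(0,\cdot)=0$. It is increasing in $t$. We define $T^y(x)$ by $u^y(T^y(x),x)=1/2$, and set $T^y(y)=0$.

We recall the linear theory \cite{BN,Fr,GF,No}. The top $\Lambda$ of the spectrum of $\partial_x^2+a$ is deterministic. For $\gamma>\Lambda$, there is a unique positive solution of
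$$\phi_\gamma''+a\phi_\gamma=\gamma\phi_\gamma\ \hbox{ in }\R,\qquad\phi_\gamma(0)=1,\quad\phi_\gamma(+\infty)=0 .$$
The function $\phi_\gamma'/\phi_\gamma$ is bounded and stationary. Almost surely, $-x^{-1}\ln\phi_\gamma(x)\to\mu(\gamma)>0$ as $x\to\pm\infty$, and $\mu$ is deterministic, continuous and strictly increasing. For the reaction $a(x)u(1-u)$, nonzero compactly supported data spread almost surely at the \emph{linear speed}
$$\cl=\inf_{\gamma>\Lambda}\frac{\gamma}{\mu(\gamma)} .$$

\begin{prop}\label{pr1}
The functions $u^y(t+T^y(0),x)$ converge locally uniformly, as $y\to-\infty$, to a front $U$, called the critical front. Its speed $c^*=c^*(f)$ is the least speed of a front, and $T^0(x)/x\to1/c^*$ almost surely as $x\to+\infty$. Moreover $c^*(f)$ is nondecreasing in $f$, and $c^*\ge\cl$, with equality if $f\le a(x)u$.
\end{prop}

This front is the critical wave of \cite{Na}. We give the construction because we need a uniform estimate that comes with it.

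In the pulled case we assume that, for some deterministic $\delta_0>0$,
\begin{equation}\label{C}
\begin{array}{l}\hbox{either all the functions $f(x,\cdot,\omega)$ are convex in $[0,\delta_0]$,}\\ \hbox{or all of them are concave in $[0,\delta_0]$.}\end{array}
\end{equation}
This holds for \eqref{fB}, whatever $B$ is. For two reactions of type $(R)$ on the same probability space, we write $\tilde f\succ f$ if $\tilde f\ge f+h(u)$ for some continuous function $h$ which is positive in $(0,1)$.

\begin{theo}[Pulled case]\label{th2}
Assume $(R)$ and \eqref{C}. A front with speed $c$ is pulled as soon as $c\ge c^*(\tilde f)$ for some $\tilde f\succ f$. In particular:
\begin{itemize}
\item[i)] every front with speed $c>c^*$ is pulled;
\item[ii)] if $c^*(\tilde f)=\cl(f)$ for some $\tilde f\succ f$, then every front is pulled.
\end{itemize}
\end{theo}

Thus a front can be pushed only if raising the growth rate at intermediate densities raises the minimal speed.

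When $c^*>\cl$, the set $\mathcal A=\{\gamma>\Lambda:\ \gamma<c^*\mu(\gamma)\}$ is open and nonempty, and we put $\lambda_-=\inf_{\mathcal A}\mu$.

\begin{theo}[Pushed case]\label{th3}
Assume $(R)$ and $c^*>\cl$. Then the following holds almost surely.
\begin{itemize}
\item[i)] The critical front $U$ is pushed.
\item[ii)] Let $u$ solve \eqref{RD} with an initial datum $0\le u_0\le1$, which is not zero almost everywhere and satisfies $u_0(x)=O(e^{-\lambda x})$ as $x\to+\infty$ for some $\lambda>\lambda_-$. There are $\tau_\infty\in\R$ and $C,\kappa>0$, depending on $u_0$ and $\omega$, such that
\begin{equation}\label{stab}
\sup_{x\ge0}|u(t,x)-U(t+\tau_\infty,x)|\le Ce^{-\kappa t}\quad\hbox{for all }t\ge0 .
\end{equation}
\end{itemize}
\end{theo}

Part ii) applies to compactly supported and to Heaviside data. In a homogeneous medium, $\lambda_-$ is the smaller root of $\lambda^2-c^*\lambda+f'(0)=0$, and we recover the basin of attraction found in \cite{Ro}. The hypothesis $c^*>\cl$ compares two averaged quantities, and puts no restriction on the local behavior of the medium.

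\begin{cor}\label{co1}
For the family \eqref{fB}, in any stationary ergodic medium satisfying $(R)$, there is a threshold $B_c\in[1,+\infty)$ with the following properties. If $B<B_c$, then $c^*=\cl$ and all fronts are pulled. If $B>B_c$, then $c^*>\cl$, the critical front is pushed and attracts steep data, and all faster fronts are pulled. The speed $c^*$ is strictly increasing in $B>B_c$.
\end{cor}

\subsection{The threshold between pulled and pushed fronts}

In a homogeneous medium, the front at the threshold is pulled. Remark~1 of \cite{GGHR} also shows, for \eqref{fB} with $a\equiv1$, that the share $p(v_0)$ of a compactly supported component tends to $0$ as $B\downarrow B_c=2$. Disorder can make the transition discontinuous.

\begin{theo}[Threshold case]\label{th4}
There is a reaction $f_\star$ satisfying $(R)$ and \eqref{C} such that, for all $\eps>0$ small enough:
\begin{itemize}
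\item[i)] for $f_\star-\eps u^2(1-u)$, one has $c^*=\cl$ and all fronts are pulled;
\item[ii)] for $f_\star$, one has $c^*=\cl$, and yet the critical front is pushed;
\item[iii)] for $f_\star+\eps u^2(1-u)$, one has $c^*>\cl$ and the critical front is pushed.
\end{itemize}
\end{theo}

The definitions of \cite{St} and \cite{GGHR} are therefore not equivalent in random media. In the example, the linear speed is set by rare fertile patches, and the infimum defining $\cl$ is reached as $\gamma\downarrow\Lambda$. The special role of this regime for KPP equations is visible in \cite{CD,NRRZ}. Between the patches, the tail of the front is steep enough for the bulk to keep its lead over the individuals behind it and to feed the front at later times.

\begin{remark}{\rm
We do not know whether \eqref{C} can be removed from Theorem~\ref{th2}. It is not used in Theorems~\ref{th1} and~\ref{th3}. Nor do we decide the nature of the front at $B=B_c$ in Corollary~\ref{co1}. Theorem~\ref{th4} and the homogeneous case show that both behaviors occur at thresholds.}
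\end{remark}

In the proofs, $M$ is a common bound for $f$, $g$ and their first derivatives, $G(t,x)$ is the heat kernel, and derivatives are often written as subscripts.

\section{The alternative between pulled and pushed fronts}\label{sec3}

\subsection{The boundary between two components}

We start with a gradient estimate of the type found in \cite{Ha}.

\begin{lem}\label{l1}
Let $0<u<1$ be an entire solution and $\ell=1-\ln u$. There is $C$, depending only on the bounds in \eqref{hypf}, such that
$$|u_x|\le C\sqrt\ell\,u,\qquad|u_t|+|u_{xx}|\le C\ell\,u,\qquad|u_x|\le C\sqrt{1-u}.$$
\end{lem}

\Proof{} Fix $(t,x)$ and write $\ell=\ell(t,x)$. For $|s|\le1/(2\ell)$ and $|x'-x|\le\ell^{-1/2}$, there holds
$$u(t+s,x')\le e^{2M}\!\!\int G(1+s,x'-y)u(t-1,y)\,dy,$$
$$u(t,x)\ge e^{-M}\!\!\int G(1,x-y)u(t-1,y)\,dy .$$
The first kernel is at most $C$ times the second when $|y-x|\le4\sqrt\ell$. The other values of $y$ contribute at most $Ce^{-\ell}$ to the first integral. Hence $u\le Cu(t,x)$ in this cylinder, and rescaled Schauder estimates give the first two bounds. The third one holds because $1-u\ge0$ and $u_{xx}$ is bounded.\carre

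In particular, $\sqrt\ell$ is Lipschitz in $x$ and $\ln\ell$ is Lipschitz in $t$. So $b=2u_x/u$ grows at most linearly in $x$, locally uniformly in $t$. If $v$ solves \eqref{comp}, the ratio $r=v/u$ solves
$$\LL r=0,\qquad\hbox{where }\ \LL=\partial_t-\partial_x^2-b\,\partial_x .$$
Let $\PP_{t_0,z}$ be the law of the diffusion
\begin{equation}\label{Z}
dZ_t=-b(t,Z_t)\,dt+\sqrt2\,d\mathcal B_t,\qquad Z_{t_0}=z,
\end{equation}
where $\mathcal B$ is a Brownian motion. If $r(t_0,\cdot)=\one_{(-\infty,z]}$, then $-r_x$ solves the Fokker--Planck equation of $Z$ with a Dirac mass at $z$ as initial datum. Thus
\begin{equation}\label{dual}
r(t,x)=\PP_{t_0,z}(Z_t\ge x).
\end{equation}
This is Siegmund's duality \cite{Si}. One may view $Z$ as the boundary between the descendants of the two sides of $z$. We define
$$\mathcal D=\Big\{\limsup_{t\to+\infty}Z_t/t\le0\Big\},\qquad S(t,z)=1-\PP_{t,z}(\mathcal D).$$
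Solutions of \eqref{Z} driven by the same noise remain ordered, so $S$ is nondecreasing in $z$. By the Markov property, $S(t,Z_t)$ is a martingale, and $S_t+S_{zz}-bS_z=0$.

\begin{lem}\label{l2}
Let $u$ be invading. For every $\delta\in(0,1/2)$ there is $\kappa_\delta>0$, depending only on $\delta$ and the constants in \eqref{hypf} and \eqref{inv}, such that $S(t,z)\le1-\kappa_\delta$ whenever $u(t,z)\ge\delta$.
\end{lem}

\Proof{} By \eqref{inv} and the last bound of Lemma~\ref{l1}, $b(t+s,z+y)\to0$ as $s\to+\infty$, uniformly in $|y|\le c_0s$. Choose $L$ so large that $|b|\le c_0/2$ in this cone for $s\ge L$, and that the event
$$1+\sqrt2\,|\mathcal B_{t+s}-\mathcal B_{t+L}|<c_0s/2\quad\hbox{for all }s\ge L$$
has probability at least $1/2$. By Lemma~\ref{l1}, $b$ is bounded in $[t,t+L]\times[z-1,z+1]$ by a constant depending on $\delta$ and $L$. Hence $Z$ stays in $[z-1,z+1]$ until time $t+L$ with a probability bounded from below. When both events occur, $Z$ never leaves the cone after time $t+L$. Its drift then tends to $0$, and $Z_{t+s}/s\to0$.\carre

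\subsection{Convergence of the components: proof of Theorem~\ref{th1}}

By L\'evy's zero-one law, $S(t,Z_t)\to\one_{\mathcal D^c}$ almost surely. Since $S$ is nondecreasing in $z$, Lemma~\ref{l2} shows that
$$\sup_{x\ge Z_t}u(t,x)\to0\quad\hbox{almost surely on }\mathcal D^c .$$
Let $v_0=u(0,\cdot)\one_{(-\infty,z]}$. By \eqref{dual} and dominated convergence,
\begin{equation}\label{step}
\begin{aligned}
\sup_{x\ge\eps t}|v(t,x)-S(0,z)u(t,x)|\le{}&\PP_{0,z}(\mathcal D,\ Z_t\ge\eps t)\\
&+\mathbf E_{0,z}\Big[\one_{\mathcal D^c}\sup_{x\ge Z_t}u(t,x)\Big]\longrightarrow0 .
\end{aligned}
\end{equation}
If $S\equiv0$, property i) follows by comparison. Indeed, for each $\eta>0$ there is $z$ such that $v_0/u(0,\cdot)\le\eta+\one_{(-\infty,z]}$.

Assume now that $S\not\equiv0$. The transition density of $Z$ is positive, so $S>0$ everywhere. Both $\mathcal D$ and $\mathcal D^c$ then have positive probability. By the zero-one law, $S$ takes values arbitrarily close to $0$ and to $1$ at arbitrarily large times. As $b$ grows at most linearly, $\PP_{t,z}(Z_{t_1}\ge z_1)$ tends to $1$ as $z\to+\infty$ and to $0$ as $z\to-\infty$, for fixed $t_1>t$ and $z_1$. It follows that $S(t,-\infty)=0$ and $S(t,+\infty)=1$ for all $t$. Therefore
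$$\Pi_t(dz)=S_z(t,z)\,dz$$
is a probability measure. Its density is continuous, and it is positive by the strong maximum principle.

By \eqref{step} and linearity, the convergence in ii) holds when $v_0/u(0,\cdot)$ is a step function. In general, $v_0/u(0,\cdot)$ lies between two step functions whose integrals against $\Pi_0$ are arbitrarily close, and ii) follows by comparison. Finally, i) and ii) exclude each other, because $u(t,\eps t)\to1$ when $\eps<c_0$.\carre

We record three consequences of this proof. First, $u$ is pushed if and only if $S$ is positive at some point. For a front in case $(R)$, this event is invariant under the flow, so it has probability $0$ or $1$. Second, if $u$ is pushed and $r$ is a bounded solution of $\LL r=0$, then
\begin{equation}\label{cons}
\int_\R r(t,x)\,\Pi_t(dx)\ \hbox{ does not depend on }t,
\end{equation}
since this integral is the limiting share of $ru$. Third, the martingale property, the monotonicity of $S$ and Lemma~\ref{l2} give
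\begin{equation}\label{tight}
\PP_{t_0,z}(Z_t\le x)\le\frac{1-S(t_0,z)}{\kappa_\delta}\qquad\hbox{whenever }t\ge t_0\hbox{ and }u(t,x)\ge\delta .
\end{equation}

\section{Preliminary lemmas in random media}\label{sec4}

From now on we assume $(R)$. Note that $f_u(x,1)\le-m$ and $a\ge m$. Property \eqref{inv} also holds for the functions $u^y$, extended by $1$ in $\{x<y\}$, with constants independent of $y$. Indeed, they are supersolutions on $\R$ and have bounded gradients for $t\ge1$, while for $t\le1$ the set $\{u^y\ge\delta\}$ extends only a bounded distance beyond $y$.

\subsection{Estimates on time-increasing solutions}

\begin{lem}\label{l3}
Let $0<U<1$ be an entire solution with $U_t>0$. The equation $U(T(x),x)=1/2$ defines a function $T$, and the following holds with deterministic positive constants.
\begin{itemize}
\item[i)] $|T(x)-T(x')|\le C(1+|x-x'|)$. Moreover, $U(t,x)\le\delta$ if $t\le T(x)-L_\delta$, and $U(t,x)\ge1-\delta$ if $t\ge T(x)+L_\delta$. The same is true of $u^y$ and $T^y$ in $\{x\ge y\}$.
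\item[ii)] $U_t\le K_2U$ everywhere, $U_t\ge K_1U$ where $U\le1/2$, and, for each $L$, $U_t\ge m_L$ where $|t-T(x)|\le L$.
\end{itemize}
\end{lem}

\Proof{} By \eqref{inv}, $U(-\infty,x)=0$ and $U(+\infty,x)=1$, and i) is a direct consequence of \eqref{inv}.

For the upper bound in ii) we use Bernstein's method. Set $\vartheta=U_t/U$, $\varrho=U_x/U$ and $\ell=1-\ln U$, so that $\vartheta=\varrho_x+\varrho^2+g$. With $\LL=\partial_t-\partial_x^2-2\varrho\,\partial_x$, one has
$$\LL\vartheta=g_uU\vartheta,\qquad\LL\varrho=g_x+g_uU\varrho,\qquad\LL\ell=\varrho^2-g .$$
Let $J=K\ell-\varrho^2$. If $K$ is large, Lemma~\ref{l1} gives $\ell\le J\le K\ell$, and
$$\LL J=K(\varrho^2-g)+2\varrho_x^2-2\varrho\,(g_x+g_uU\varrho)\ge\vartheta-C'$$
for some $C'>0$. For $t>t_0$, define
$$\overline\vartheta=2C'+2eKM\big(1-e^{-J/K}\big)+\frac{2J}{t-t_0}.$$
At a point where $\vartheta>\overline\vartheta$, we have $\vartheta-C'\ge\vartheta/2\ge J/(t-t_0)$. Using the concavity of $1-e^{-J/K}$ in $J$ and the bound $e^{-J/K}\ge U/e$, we get at such a point
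$$\LL\overline\vartheta\ge2MU(\vartheta-C')+\frac2{t-t_0}\Big(\vartheta-C'-\frac J{t-t_0}\Big)\ge MU\vartheta\ge\LL\vartheta .$$
By Lemma~\ref{l1}, $\vartheta\le C\ell\le\overline\vartheta$ when $t-t_0$ is small. Moreover $\vartheta$ grows at most quadratically in $x$, and $\varrho$ at most linearly. The maximum principle gives $\vartheta\le\overline\vartheta$ for $t>t_0$. Letting $t_0\to-\infty$, we obtain $\vartheta\le K_2$.

Next, there is $s_0>0$ such that
\begin{equation}\label{dbl}
U(t+s_0,x)\ge\min(2U(t,x),3/4).
\end{equation}
Indeed, let $R$ satisfy $(\pi/2R)^2=m/8$. Harnack's inequality gives $U(t+1,\cdot)\ge cU(t,x)$ in $[x-R,x+R]$. The function $(s,x')\mapsto cU(t,x)e^{ms/8}\cos(\pi(x'-x)/2R)$ is a subsolution in this interval as long as it stays below $3/4$. Together with $U_t>0$, this proves \eqref{dbl}.

If $U(t,x)\le1/2$, then \eqref{dbl} yields $U(t-1-s_0,x)\le U(t-1,x)/2$. So, for some $t'\in[t-1-s_0,t-1]$,
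$$U_t(t',x)\ge\frac{U(t-1,x)}{2s_0}\ge\frac{e^{-K_2}}{2s_0}\,U(t,x).$$
The function $U_t$ is a positive solution of the linearized equation. Harnack's inequality then gives $U_t\ge K_1U$ at $(t,x)$. It also gives $U_t(t,x)\ge c(L)\,U_t(T(x)-L-1,x)\ge m_L$ when $|t-T(x)|\le L$.\carre

For a front with speed $c$, Lemma~\ref{l3} and the ergodic theorem imply that $T(x)/x\to1/c$ almost surely as $x\to\pm\infty$.

\begin{lem}\label{l4}
Let $V$ be a front for $f$ with speed $c$ and arrival times $T_V$, and let $\sigma\ge1$. Assume that $w(t,x)=V(\sigma t,x)$ is a supersolution for a reaction $\tilde f$ of type $(R)$. Then the times $\tilde T^0$ associated with $\tilde f$ satisfy $\tilde T^0(x)\ge T_V(x)/\sigma-C$ for $x>0$.
\end{lem}

\Proof{} Let $m$ be a constant in $(R)$ for both reactions, and choose $\delta<1/4$ such that $\tilde f_u\le-m/2$ in $[1-\delta,1]$. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ in $[0,1-2\delta]$ and $\zeta=1$ in $[1-\delta,1]$. Put $\nu=\sqrt{m/2}$ and
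$$\overline u=w+\delta e^{-\nu x}\zeta(w),\qquad\hbox{where $w$ is evaluated at }(t+\tau(t),x),$$
with $\tau'>0$. Take $\tau(0)$ so large that $w>1-\delta$ for $t\ge0$ and $0\le x\le c_0t$. Then $\overline u(t,0)\ge1$.

At points where $\overline u<1$, the function $\overline u$ is a supersolution if $w\le1-2\delta$ or $w\ge1-\delta$. In the remaining layer one has $x\ge c_0t$, and $w_t\ge c'>0$ by Lemma~\ref{l3}. There,
$$\overline u_t-\overline u_{xx}-\tilde f(x,\overline u)\ge c'\tau'(t)-Ce^{-\nu c_0t}.$$
We choose $\tau'=(C/c')e^{-\nu c_0t}$, so that $\tau$ is bounded. Then $\tilde u^0\le\overline u$. Since $\overline u=w$ where $w\le1/2$, the lemma follows.\carre

\subsection{The critical front: proof of Proposition~\ref{pr1}}

Say that $u$ is \emph{steeper} than $w$ if there are no $t$ and $x_1<x_2$ such that $u(t,x_1)<w(t,x_1)$ and $u(t,x_2)>w(t,x_2)$. Let $0<w<1$ be an entire solution. The difference $u^y-w$ is positive at $x=y$ and negative at $t=0$. By Sturm's principle on the number of sign changes \cite{An}, $u^y$ is steeper than $w$.

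Comparison with $e^{(M+1)t-(x-y)}$ gives $T^y(x)\ge(x-y)/(M+1)-1$. Hence, as $y\to-\infty$, the functions
$$\hat u^y(t,x)=u^y(t+T^y(0),x)$$
converge along subsequences to entire solutions $U$ with $U(0,0)=1/2$ and $U_t\ge0$. Each limit is steeper than every entire solution with values in $(0,1)$. By \eqref{inv} it is not stationary, so $U_t>0$.

Two entire solutions with this steepness property and with value $1/2$ at $(0,0)$ coincide. Indeed, their difference cannot take both signs at a given time $t<0$, and then it vanishes at that time by the strong maximum principle. Hence the whole family $\hat u^y$ converges. The same uniqueness statement gives the identity in \eqref{stat}.

The random variables
$$e_n=\sup_{y\le-n}|T^y(1)-T^y(0)-T(1)|$$
are uniformly bounded and tend to $0$ as $n\to+\infty$. Integrate $T^y(z+1)-T^y(z)$ and $T(z+1)-T(z)$ with respect to $z\in[x,x']$. By Lemma~\ref{l3}, for $y\le x\le x'$ and $n\ge1$,
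$$|T^y(x')-T^y(x)-T(x')+T(x)|\le Cn+\int_x^{x'}e_n(\pi_z\omega)\,dz .$$
We apply the ergodic theorem and let $n\to+\infty$. This gives $T^0(x)/x\to\E\,T(1)$ as $x\to+\infty$. In particular $\E\,T(1)\ge1/(M+1)$, and $U$ is a front. With $c^*=1/\E\,T(1)$, we also get
\begin{equation}\label{unif}
\limsup_{x\to-\infty}\ \sup_{y\le x}\frac{T^y(0)-T^y(x)}{|x|}\le\frac1{c^*}\qquad\hbox{almost surely.}
\end{equation}

Lemma~\ref{l4} with $\sigma=1$ shows that every front has speed at least $c^*$. The monotonicity of $c^*$ in $f$ follows by comparing the functions $u^0$. For small $\theta>0$, one has $f\ge a(x)u(1-u/\theta)$ in $[0,\theta]$. So $u^0$ lies above $\theta$ times a solution for the reaction $a(x)u(1-u)$ with compactly supported datum, and $c^*\ge\cl$. If $f\le a(x)u$, then $u^0\le e^{\gamma t}\phi_\gamma(x)$ for all $\gamma>\Lambda$, whence $c^*\le\cl$.\carre

\section{The description of pulled fronts}\label{sec5}

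We prove Theorem~\ref{th2} in its contrapositive form. In this section, $U$ is a \emph{pushed} front for $f$ with speed $c$, and $\LL$, $S$, $\Pi_t$ are associated with $U$. We let $\tilde f\ge f+h(u)$, with $h>0$ in $(0,1)$, and denote by $\tilde U$ and $\tilde T$ the critical front of $\tilde f$ and its arrival times. The goal is to show that $c^*(\tilde f)>c$.

Because $U$ is pushed, its far leading edge can be removed at a small cost, which the extra growth $h$ pays for. We shall deduce that $\tilde U$ overtakes every time shift of $U$.

\subsection{Removing the leading edge}

Fix $\delta\in(0,1/8)$ with $\delta\le\delta_0$ and $f_u\le-m/2$ in $[1-2\delta,1]$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ in $[0,\delta]$ and $\chi=0$ in $[2\delta,1]$. According to the two cases in \eqref{C}, we set
$$\begin{array}{lll}
H=\chi(U)\big(U_t-\frac{K_1}2U\big)+1-\chi(U),&\beta=\frac{K_1}{2K_2}&\hbox{in the convex case},\\[4pt]
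H=\chi(U)\,U+1-\chi(U),&\beta=\frac12&\hbox{in the concave case}.
\end{array}$$
By Lemma~\ref{l3} and parabolic estimates, $C^{-1}U\le H\le CU$, and $V_H=(H_t-H_{xx})/H$ is bounded. It vanishes where $U>2\delta$. We claim that, where $U\le\delta$,
\begin{equation}\label{key}
\beta g(x,U)+(1-\beta)V_H\ge\frac{f(x,U)-f(x,s)}{U-s}\qquad\hbox{for all }0\le s<U .
\end{equation}
In the concave case, $V_H=g(x,U)$ and \eqref{key} is immediate. In the convex case, with $\vartheta=U_t/U$,
$$V_H=g+(f_u-g)\,\frac{\vartheta}{\vartheta-K_1/2}.$$
Here $f_u-g\ge0$, and $(1-\beta)\vartheta\ge\vartheta-K_1/2$ because $\vartheta\le K_2$. The left side of \eqref{key} is thus at least $f_u(x,U)$, and \eqref{key} follows from convexity.

We also introduce
$$k(t,x)=\frac m2\,\inf_{y\le x}\big(1-\chi(U(t,y))\big).$$
This function is Lipschitz, nonincreasing in $x$, and takes values in $[0,m/2]$. It vanishes where $U\le\delta$.

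For $\eta\in(0,1)$, define $z(t)$ by $S(t,z(t))=1-\eta$. Given $t_0$, let $Q$ be the bounded solution of
$$\LL Q=-kQ\quad\hbox{for }t>t_0,\qquad Q(t_0,\cdot)=\eta+\one_{(z(t_0),+\infty)} .$$
It is positive. It is nondecreasing in $x$, by the Feynman--Kac formula and the ordering of trajectories.

\begin{lem}\label{l5}
There are deterministic constants $\eta$ and $C$ with the following property. Assume that, for some $s,t_0\in\R$,
\begin{equation}\label{Hs}
\tilde U(t_0-s,x)\ge(1-\eta^\beta)\,U(t_0,x)\quad\hbox{for all }x\le z(t_0).
\end{equation}
Then, for all $t>t_0$ and $x\in\R$,
$$\tilde U(t-s,x)\ge\big(1-CQ(t,x)^\beta\big)\,U(t,x),$$
and $CQ(t,x)^\beta\le\delta/2$ wherever $U(t,x)\ge\delta$.
\end{lem}

\Proof{} Let $D=K(UQ)^\beta H^{1-\beta}$, where the constant $K$ is chosen so that $UQ^\beta\le D\le CUQ^\beta$. These constants do not depend on $\eta$. By \eqref{Hs}, $\tilde U(t_0-s,\cdot)\ge U-D$ at time $t_0$.

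From \eqref{dual} and \eqref{tight}, $Q\le\eta(1+1/\kappa_\delta)$ wherever $U\ge\delta$. Hence $D\le CQ^\beta\le C'\eta^\beta\le\delta/2$ in that set, if $\eta$ is small.

The function $UQ$ solves $w_t=w_{xx}+(g-k)w$, where $g=g(x,U)$. The concavity of the geometric mean therefore gives
$$D_t-D_{xx}\ge\big[\beta(g-k)+(1-\beta)V_H\big]D .$$
So $U-D$ is a subsolution for $\tilde f$, in the set where it is positive, provided that
\begin{equation}\label{need}
\big[\beta(g-k)+(1-\beta)V_H\big]D\ge f(x,U)-f(x,U-D)-h(U-D).
\end{equation}
Where $U\le\delta$, one has $k=0$, and \eqref{need} follows from \eqref{key}. Where $U\ge1-\delta$, the left side is at least $-mD/2$ and the right side is at most $-mD/2$. Where $\delta\le U\le1-\delta$, the left side is at least $-C''D$, and the right side is at most $MD-\min_{[\delta/2,1-\delta]}h$. Thus \eqref{need} holds there too if $\eta$ is small. The comparison principle completes the proof.\carre

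\subsection{The gain in speed: proof of Theorem~\ref{th2}}

Fix $\eta$ as in Lemma~\ref{l5}, and $\sigma>0$ such that $e^{-K_2\sigma}>1-\eta^\beta$. For $R$ large and then $c_1>0$ small, the event
$$\mathcal G=\Big\{z(\sigma)\le R,\ \ k=\tfrac m2\hbox{ in }[1,2]\times(-\infty,-R],\ \ \min_{1\le t\le2}\Pi_t([-R-1,-R])\ge c_1\Big\}$$
has positive probability. Almost surely, there is then a sequence $y_j\to+\infty$ with $\pi_{y_j}\omega\in\mathcal G$. We put $t_j=T(y_j)$, so that $t_j\to+\infty$.

Assume that \eqref{Hs} holds for some $s$ and $t_0$. By \eqref{cons} and Duhamel's formula,
$$\int_{t_0}^{+\infty}\!\!\int_\R k\,Q\,d\Pi_t\,dt\le\int_\R Q(t_0,\cdot)\,d\Pi_{t_0}\le2 .$$
Since $Q$ is nondecreasing in $x$, the definition of $\mathcal G$ yields
$$\int_{t_j+1}^{t_j+2}Q(t,y_j-R-1)\,dt\to0\quad\hbox{as }j\to+\infty .$$
We apply Harnack's inequality to $UQ$, and note that $U(t_j,y_j+R)$ is bounded from below by Lemma~\ref{l1}. This gives $Q(t_j,y_j+R)\to0$.

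Now $z(t_j+\sigma)\le y_j+R$. Hence, for $j$ large and all $x\le z(t_j+\sigma)$, Lemmas~\ref{l5} and~\ref{l3} give
$$\tilde U(t_j-s,x)\ge(1-o(1))\,e^{-K_2\sigma}\,U(t_j+\sigma,x)\ge(1-\eta^\beta)\,U(t_j+\sigma,x).$$
In other words, \eqref{Hs} holds with $(s,t_0)$ replaced by $(s+\sigma,t_j+\sigma)$.

Property \eqref{Hs} is true for $t_0=0$ and $s$ very negative, because $\tilde U(t,\cdot)\to1$ uniformly in $(-\infty,z(0)]$ as $t\to+\infty$. By induction, it is true for arbitrarily large $s$, with some $t_0$ depending on $s$. For each such $s$, Lemma~\ref{l5} gives $\tilde U(T(x)-s,x)\ge1/4$ for all large $x$. By Lemma~\ref{l3}, $\tilde T(x)\le T(x)-s+C$ for all large $x$, with $C$ independent of $s$. We conclude that
$$T(n)-\tilde T(n)\to+\infty\quad\hbox{almost surely as }n\to+\infty .$$
The left side is the $n$-th partial sum of a bounded stationary sequence. By Kesten's theorem \cite{Ke}, such sums satisfy $\liminf_n n^{-1}(T(n)-\tilde T(n))>0$ almost surely on the event where they tend to $+\infty$. Hence $1/c>1/c^*(\tilde f)$, which proves the main assertion of Theorem~\ref{th2}.

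Statement ii) follows, since every front has speed at least $\cl$. To prove i), let $U^*$ be the critical front of $f$. By Lemma~\ref{l3}, there is a smooth function $h$ on $[0,1]$, positive in $(0,1)$ and vanishing at $0$ and $1$, such that $U^*_t\ge h(U^*)$. Then $U^*((1+\eps)t,x)$ is a supersolution for $f+\eps h$. Lemma~\ref{l4} gives $c^*(f+\eps h)\le(1+\eps)c^*(f)$. If $c>c^*(f)$, the main assertion thus applies with $\tilde f=f+\eps h$ and $\eps$ small.\carre

\section{The description of pushed fronts}\label{sec6}

In this section $c^*>\cl$ and $U$ is the critical front. Fix $\gamma\in\mathcal A$, and $\eps>0$ such that $\gamma+\eps<c^*\mu(\gamma)$. The function
$$W(t,x)=e^{(\gamma+\eps)t}\phi_\gamma(x)$$
solves $W_t=W_{xx}+(a+\eps)W$. Its essential property is that it decays exponentially along the front:
\begin{equation}\label{decay}
\frac{\ln W(T(x),x)}x\to\frac{\gamma+\eps}{c^*}-\mu(\gamma)<0\quad\hbox{as }x\to\pm\infty .
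\end{equation}
We choose $\delta\in(0,1/4)$ such that $f_u\le-m/2$ in $[1-\delta,1]$ and
\begin{equation}\label{quot}
\frac{f(x,s)-f(x,s')}{s-s'}\le a(x)+\eps\quad\hbox{if }0\le s'<s\le1\hbox{ and }s\notin(2\delta,1-\delta).
\end{equation}
This is clearly possible for $s\le2\delta$. For $s\ge1-\delta$, fix $\delta'$ such that $f_u<0$ in $[1-\delta',1]$. The quotient is negative if $s'\ge1-\delta'$. Otherwise it is at most $M\delta/(\delta'-\delta)$, which is less than $m$ for small $\delta$.

\subsection{Preliminary lemmas}

\begin{lem}\label{l6}
Almost surely, $U(t,x)/W(t,x)\to0$ as $x\to\pm\infty$, for every $t$.
\end{lem}

\Proof{} The limit at $-\infty$ is clear, since $\phi_\gamma(-\infty)=+\infty$. Consider the functions $\hat u^y$ of Section~\ref{sec4}, and put $\hat T^y=T^y-T^y(0)$. Since $\hat u^y$ is steeper than $U(\cdot+1,\cdot)$ and lies below it at $(0,0)$, we have $\hat u^y(0,x)\le U(1,x)$ for $x>0$. So there is $x_1>0$, independent of $y$, such that $\hat u^y(t,x)<\delta$ for $t\le0$ and $x\ge x_1$.

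By \eqref{unif} and Lemma~\ref{l3}, $W(\hat T^y(x),x)$ is bounded from below by a positive constant, uniformly in $y<0$ and $x\in[y,x_1]$. If $t\le0$ and $\hat u^y(t,x)\ge\delta$, then $x\le x_1$ and $t\ge\hat T^y(x)-L_\delta$. Hence there is $K=K(\omega)$, independent of $y$, such that $\hat u^y\le1\le KW$ at all these points, which include the boundary $x=y$.

Where $\hat u^y<\delta$, the function $\hat u^y$ is a subsolution of the equation of $W$, by \eqref{quot}. It vanishes at its initial time. Thus $\hat u^y\le KW$ for $t\le0$, and $U(0,\cdot)\le K\phi_\gamma$. The same argument applies to a slightly larger $\gamma'\in\mathcal A$, and $\phi_{\gamma'}/\phi_\gamma\to0$ at $+\infty$. This proves the lemma for $t=0$. The other times follow from $0<U_t\le K_2U$.\carre

Given an integer $P\ge1$, set $L=P+L_\delta$. For $y\in\R$, define
$$W_y=\frac W{W(T(y),y)},\qquad N_y(t)=\sup\big\{W_y(t,x):\ |t-T(x)|\le L\big\},$$
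$$\Gamma(y)=\int_{T(y)}^{+\infty}N_y(t)\,dt+\sup\big\{W_y(t,x):\ T(y)\le t\le T(x)+L\big\}.$$
Note that $W_0=W$. By \eqref{decay} and \eqref{stat}, $\Gamma$ is an almost surely finite stationary process. The next lemma adapts the barriers of Fife and McLeod \cite{FM}.

\begin{lem}\label{l7}
There is a deterministic $C_P$ with the following property. Let $A\ge C_P\Gamma(y)$, $t_0\ge T(y)$, $0<q\le1/A$ and $|\tau|+Aq\le P$, and let $0\le u\le1$ be a solution. If $u\le U(t+\tau,x)+qW_y$ at $t=t_0$, then
$$u\le U(t+\tau+Aq,x)+qW_y\quad\hbox{for all }t\ge t_0 .$$
If $u\ge U(t+\tau,x)-qW_y$ at $t=t_0$, then $u\ge U(t+\tau-Aq,x)-qW_y$ for all $t\ge t_0$.
\end{lem}

\Proof{} Let $C_P=\max(1/\delta,M/m_{L+P})$ and
$$\tau(t)=\tau+\frac{Mq}{m_{L+P}}\int_{t_0}^tN_y(s)\,ds\ \in[\tau,\tau+Aq].$$
Put $\overline u=U(t+\tau(t),x)+qW_y$. At points where $\overline u<1$,
$$\overline u_t-\overline u_{xx}-f(x,\overline u)=\tau'(t)\,U_t+qW_y\Big(a+\eps-\frac{f(x,\overline u)-f(x,U)}{\overline u-U}\Big),$$
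where $U$ is evaluated at $(t+\tau(t),x)$. If $t\le T(x)-L$, then $U\le\delta$ and $qW_y\le\delta$. If $t\ge T(x)+L$, then $U\ge1-\delta$. In both cases the right side is nonnegative by \eqref{quot}. If $|t-T(x)|\le L$, it is at least $\tau'(t)m_{L+P}-MqN_y(t)=0$. So $\min(\overline u,1)$ is a supersolution. The same computation, with $\tau(t)$ decreasing at the same rate, shows that $\max(U(t+\tau(t),x)-qW_y,0)$ is a subsolution.\carre

\subsection{The inside structure: proof of Theorem~\ref{th3}\,i)}

Take $P=1$. By \eqref{quot} with $s'=0$, one has $g(x,U)\le a+\eps$ outside the strip $\{|t-T(x)|\le L\}$. In the strip, $U$ is bounded from below. Therefore, for a large constant $C$,
$$\overline v=W+C\,U\int_0^tN_0(s)\,ds$$
is a supersolution of \eqref{comp}. It is bounded along the curve $\{(T(x),x):\ T(x)\ge0\}$.

Let $v$ be the component issued from $U(0,\cdot)\one_{(R,+\infty)}$. By Lemma~\ref{l6}, $v\le\eta\,\overline v$, where $\eta\to0$ as $R\to+\infty$. For $R$ large we get $v\le1/4$ along the curve. The component $U-v$ vanishes initially in $(R,+\infty)$, and it stays above $1/4$ along the curve. Since $T(x)/x\to1/c^*$, the front is not pulled. By Theorem~\ref{th1}, it is pushed.\carre

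\subsection{Global attraction: proof of Theorem~\ref{th3}\,ii)}

We use the squeezing technique of Chen \cite{Ch}, at a sequence of favorable places. Choose $\gamma\in\mathcal A$ with $\mu(\gamma)<\lambda$, so that $u_0\le C\phi_\gamma$ in $\R$. The parameters $\gamma$, $\eps$ and $P$ can be taken in countable sets, so a single set of full measure serves for all $u_0$.

\medskip\noindent\emph{Step 1: trapping.} We apply Lemma~\ref{l7} with $P=1$, $y=0$, $\tau=0$ and $q=1/A$. By Lemma~\ref{l6}, the positive part of $U(0,\cdot)-qW(0,\cdot)$ is compactly supported, and its maximum is less than $1$. It therefore lies below $u(t_1,\cdot)$ for $t_1$ large. On the other hand, $u_0\le qW(t_2,\cdot)$ for $t_2$ large. Using Lemma~\ref{l7} for $u(\cdot+t_1,\cdot)$ and $u(\cdot-t_2,\cdot)$, we find a new integer $P$ and a constant $C_0$ such that
\begin{equation}\label{trap}
U(t-P+1,x)-C_0W\le u\le U(t+P-1,x)+C_0W\quad\hbox{for }t\ge t_1 .
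\end{equation}
This value of $P$ is now fixed.

\medskip\noindent\emph{Step 2: contraction at one place.} By Lemma~\ref{l6}, we can choose $A\ge1$, and then $R$, such that the following holds with probability greater than $1/2$, for each given $y$:
\begin{equation}\label{good}
\begin{gathered}
C_P\Gamma(y)\le A,\\
K_2\,U(T(y)+1+P,x)\le\frac{W_y(T(y)+1,x)}{4A}\quad\hbox{for }|x-y|\ge R .
\end{gathered}
\end{equation}
Let $y$ satisfy \eqref{good}. Suppose that, at time $t=T(y)$,
\begin{equation}\label{sand}
U(t+\tau^-,x)-qW_y\le u\le U(t+\tau^+,x)+qW_y ,
\end{equation}
where $-P\le\tau^-\le\tau^+\le P$, and put $d=\tau^+-\tau^-$. By Lemma~\ref{l3}, at that time one of the functions $u-U(t+\tau^-,\cdot)$ and $U(t+\tau^+,\cdot)-u$ has an integral over $[y,y+1]$ of at least $c'd$, where $c'>0$ depends only on $P$ and the constants in $(R)$. Assume it is the first one, the other case being symmetric.

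The function $w=u-U(t+\tau^-,x)$ solves a linear equation whose zero order coefficient is bounded by $M$. Hence
$$w(T(y)+1,\cdot)\ge e^{-M}G(1,\cdot)*w^+(T(y),\cdot)-e^MG(1,\cdot)*w^-(T(y),\cdot),$$
where $w^\pm$ are the positive and negative parts of $w$. Since $w^-\le qW_y$ and $\phi_\gamma'/\phi_\gamma$ is bounded, we obtain
$$w\ge c_1d\,\one_{[y-R,y+R]}-C_1qW_y\quad\hbox{at time }T(y)+1,$$
with deterministic constants $c_1>0$ and $C_1\ge1$. Let $c_2=\min(c_1/K_2,1/(2P))$ and $\sigma=c_2d\le1$. The bound $U_t\le K_2U$ and \eqref{good} give, at time $T(y)+1$,
$$u\ge U(t+\tau^-+\sigma,x)-\Big(C_1q+\frac\sigma{4A}\Big)W_y .$$
Assume also that
\begin{equation}\label{small}
|\tau^\pm|\le P-3/4\qquad\hbox{and}\qquad AC_1q\le1/4 .
\end{equation}
Then Lemma~\ref{l7} applies to both bounds. For all $t\ge T(y)+1$, the inequalities \eqref{sand} hold with $\tau^-$, $\tau^+$ and $q$ replaced respectively by
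$$\tau^-+\tfrac34c_2d-AC_1q,\qquad\tau^++AC_1q,\qquad C_1q+d .$$
In the symmetric case, the gain $\frac34c_2d$ is subtracted from $\tau^+$ instead.

\medskip\noindent\emph{Step 3: iteration.} Choose $\theta>0$ such that
$$16AC_1\theta\le c_2\qquad\hbox{and}\qquad AC_1\theta\,(1+4P/c_2)\le1/4 .$$
Call $y$ \emph{good} if \eqref{good} holds and if $T(x)\ge T(y)+1$ and $W_y(T(x),x)\le\theta$ for all $x\ge y+y_*$. By \eqref{decay}, a given point is good with positive probability when the constant $y_*$ is large. By the ergodic theorem, there are good points $y_j$ with $y_{j+1}\ge y_j+y_*$ and $y_j=O(j+1)$. We take $y_0$ so large that $T(y_0)\ge t_1$ and $q_0:=C_0W(T(y_0),y_0)\le\theta$.

By \eqref{trap}, the inequalities \eqref{sand} hold at $y_0$, with $\tau_0^\pm=\pm(P-1)$ and $q=q_0$. Note that $W_{y_j}\le\theta W_{y_{j+1}}$. As long as \eqref{small} holds, Step~2 therefore yields \eqref{sand} at $y_{j+1}$, with
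$$d_{j+1}=\big(1-\tfrac34c_2\big)d_j+2AC_1q_j,\qquad q_{j+1}=\theta\,(C_1q_j+d_j).$$
The quantity $E_j=d_j+4AC_1q_j$ satisfies
$$E_0\le2P,\qquad E_{j+1}\le(1-c_2/2)E_j,\qquad q_{j+1}\le\theta E_j .$$
Hence $AC_1\sum_jq_j\le AC_1\theta(1+4P/c_2)\le1/4$. At step $j$, each end of the interval $[\tau_j^-,\tau_j^+]$ moves outwards by at most $AC_1q_j$. So \eqref{small} holds at every step, by induction.

It follows that $\tau_j^\pm$ converge geometrically to a common limit $\tau_\infty$. We apply Lemma~\ref{l7} in each interval $[T(y_j),T(y_{j+1})]$, and use the bound on $\Gamma(y_j)$ and the fact that $T(y_{j+1})=O(j+1)$. This gives $C,\kappa>0$ such that
\begin{equation}\label{ahead}
|u(t,x)-U(t+\tau_\infty,x)|\le Ce^{-\kappa t}\quad\hbox{for }0\le t\le T(x)+L .
\end{equation}

\medskip\noindent\emph{Step 4: behind the front.} By \eqref{trap} and \eqref{decay}, $u(T(x)+P,x)\ge1/4$ for large $x$. By \eqref{inv}, which holds for $u$ at times $t\ge1$, both $u$ and $U(\cdot+\tau_\infty,\cdot)$ are at least $1-\delta$ in the set
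$$\{x\ge0,\ t\ge T(x)+L,\ t\ge t_3\},$$
for $t_3$ large. In this set, their difference solves a linear equation with zero order coefficient at most $-m/2$. It is $O(e^{-\kappa t})$ on the curve $t=T(x)+L$, by \eqref{ahead}.

It is also exponentially small at $x=0$. Indeed, both solutions are at least $1-\delta$ in the cone $\{|x|\le c_0t\}$ at large times. Their distance to $1$ is bounded there by the supersolution $Ce^{-\kappa't}\cosh(\nu x)$, where $\nu^2=m/4$ and $\kappa'=\min(m/4,\nu c_0)$. The maximum principle gives \eqref{stab}, with a smaller $\kappa$.\carre

\Proof{ of Corollary~\ref{co1}} The function $f_B$ satisfies \eqref{C}, being concave near $0$ if $B\le1$ and convex near $0$ if $B>1$. Moreover $f_{B'}\succ f_B$ when $B'>B$, and $\cl$ does not depend on $B$. By Proposition~\ref{pr1}, $c^*$ is nondecreasing in $B$ and equals $\cl$ for $B\le1$. Comparison with the homogeneous reaction $mu(1-u)(1+Bu)$ gives $c^*\ge\sqrt{mB/2}$ for $B\ge2$ \cite{HR}. Thus $B_c=\sup\{B:\ c^*(f_B)=\cl\}$ belongs to $[1,+\infty)$. All the statements now follow from Theorems~\ref{th2} and~\ref{th3}.\carre

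\section{The description of the threshold}\label{sec7}

This section contains the proof of Theorem~\ref{th4}.

\subsection{A medium with rare fertile patches}

Take a Poisson process on $\R$ with intensity $\rho\in(0,1]$. Let $\mathcal O$ be the set of points at distance less than $1$ from it, and let $\varphi$ be a smooth probability density supported in $[-1,1]$. We set
$$a=1+2\,\varphi*\one_{\mathcal O}.$$
This function is stationary and ergodic, with bounded derivatives of all orders, and $1\le a\le3$. It equals $3$ on arbitrarily long intervals, so $\Lambda=3$.

Let $\phi$ be the positive decreasing solution of $\phi''=(3-a)\phi$ with $\phi(0)=1$ and $\phi(+\infty)=0$. The function $\psi=-\phi'/\phi$ is stationary and takes values in $(0,\sqrt2]$. Put
$$\mu_0=\E\,\psi(0),\qquad\nu_0=\E\int_0^{+\infty}\phi^2(x)\,dx .$$
We claim that, for $\rho$ small enough,
\begin{equation}\label{gap}
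3\nu_0<\mu_0 .
\end{equation}
Indeed, $a\equiv1$ in $[6j,6j+1]$ with probability at least $e^{-5}$, independently for different $j$. Across each such interval, $\phi$ is divided by at least $\cosh\sqrt2$. So $\E\,\phi^2(x)$ decays exponentially, and $\nu_0<+\infty$. Couple the media by thinning. As $\rho\downarrow0$, the function $\phi$ decreases to $e^{-\sqrt2x}$ in $[0,+\infty)$, and $\psi(0)\to\sqrt2$. By dominated convergence, $\mu_0\to\sqrt2$ and $3\nu_0\to3/(2\sqrt2)<\sqrt2$. This proves the claim, and we fix such a $\rho$.

For $\gamma>3$, one has $\phi_\gamma\le\phi$ in $[0,+\infty)$. Integrating the derivative of the Wronskian of $\phi$ and $\phi_\gamma$, we find
$$\phi'(0)-\phi_\gamma'(0)=(\gamma-3)\int_0^{+\infty}\phi\,\phi_\gamma\,dx\le(\gamma-3)\int_0^{+\infty}\phi^2\,dx .$$
Taking expectations and using \eqref{gap}, we get $\mu(\gamma)\le\mu_0+(\gamma-3)\nu_0\le\gamma\mu_0/3$. Thus
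\begin{equation}\label{clin}
\cl\ge3/\mu_0 .
\end{equation}

\subsection{A pushed front with the linear speed: proof of Theorem~\ref{th4}}

We compose a solution of the linearized equation with a concave function. This device is used in \cite{TZZ} to build sub- and supersolutions. Here we choose the reaction so as to get an exact solution.

Let $\Theta:[0,+\infty)\to[0,1)$ be smooth, increasing and concave, with $\Theta(w)=w$ for $w\le1/4$ and $\Theta(w)=1-1/w$ for $w\ge3$. Define $f_1$ and $f_2$ by
$$f_1(\Theta(w))=w\,\Theta'(w),\qquad f_2(\Theta(w))=-w^2\,\Theta''(w)\ge0 .$$
Then $f_1(u)=u$ and $f_2(u)=0$ near $0$, while $f_1(u)=1-u$ and $f_2(u)=2(1-u)$ near $1$. The reaction
$$f_\star(x,u)=a(x)f_1(u)+\psi(x)^2f_2(u)$$
satisfies $(R)$. It equals $a(x)u$ for $u\le1/4$, so it satisfies \eqref{C}. Let $\Theta(w_0)=1/2$. A direct computation shows that
$$V(t,x)=\Theta\big(w_0\,e^{3t}\phi(x)\big)$$
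is a front for $f_\star$, with arrival times $-\frac13\ln\phi(x)$ and speed $3/\mu_0$. By Proposition~\ref{pr1} and \eqref{clin},
$$c^*(f_\star)=\cl=3/\mu_0 .$$

Let $U$ be the critical front of $f_\star$, with arrival times $T$. It is steeper than every time shift of $V$. Comparing $U$ with the shift of $V$ that takes the same value at a given point, we obtain
\begin{equation}\label{slope}
-U_x/U\ge\psi(x)\qquad\hbox{wherever }U\le1/4 .
\end{equation}

Consider the diffusion $dY_t=2\psi(Y_t)\,dt+\sqrt2\,d\mathcal B_t$, $Y_0=0$, whose generator is $\phi^2\partial_x(\phi^{-2}\partial_x)$. We argue as for random walks in a random environment \cite{So}. Let $\tau_n$ be the time at which $Y$ reaches $n$. Given the medium, the mean of $\tau_1$ is
$$\int_0^1\phi^2(x)\int_{-\infty}^x\phi^{-2}(y)\,dy\,dx .$$
By stationarity, the expectation of this quantity is $\nu_0$. Under the joint law of the medium and the noise, the sequence $(\tau_{n+1}-\tau_n)$ is stationary. Hence $\tau_n/n$ converges almost surely to a limit with mean $\nu_0$. By \eqref{gap}, this limit is less than $\mu_0/3=1/c^*$ with positive probability.

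Given the medium, the probability that $Y$ returns from $n$ to $(1-\eta)n$ is
$$\int_n^{+\infty}\phi^2\,dx\ \Big/\int_{(1-\eta)n}^{+\infty}\phi^2\,dx=e^{-2\eta\mu_0n+o(n)} .$$
This is summable in $n$ for every $\eta>0$. By the Borel--Cantelli lemma, $\liminf_{t\to+\infty}Y_t/t>c^*$ with positive probability. Since $T(x)/x\to1/c^*$, there is a deterministic $s>0$ such that, with positive probability, one also has
$$U(t-s,x)\le1/8\qquad\hbox{for all }t\ge0\hbox{ and }x\ge Y_t .$$

Let $Z$ be the diffusion \eqref{Z} associated with $U$, started from $0$ at time $-s$ and driven by the same noise, shifted in time. By \eqref{slope} and the comparison theorem for one-dimensional diffusions, $Z_{t-s}\ge Y_t$ until the first time at which $U(t-s,Z_{t-s})=1/4$. On the above event, this time never comes. Then $\liminf Z_t/t>0$. So $S(-s,0)>0$ with positive probability, and $U$ is almost surely pushed. This proves ii).

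For small $\eps$, the reactions $f_\star\pm\eps u^2(1-u)$ satisfy $(R)$ and \eqref{C}, and have the same linearization as $f_\star$. We have $f_\star\succ f_\star-\eps u^2(1-u)$ and $c^*(f_\star)=\cl$, so i) follows from Proposition~\ref{pr1} and Theorem~\ref{th2}\,ii). Finally, $U$ is pushed, so Theorem~\ref{th2} gives $c^*(f_\star+\eps u^2(1-u))>\cl$. Theorem~\ref{th3} then yields iii).\carre

\end{document}
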